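\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\offd}{\operatorname{offd}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\KK}{\mathcal{K}}

\begin{document}
\title{Sharp operator norm bounds for masked sample covariances\\ and correlated Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\hS$ be the sample covariance of $n$ observations in $\R^p$ and let $M$ be a fixed symmetric mask. Banding, tapering and localization all estimate $\Sigma$ by the Hadamard product $M\circ\hS$. The general bounds of Levina and Vershynin and of Chen, Gittens and Tropp on
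\[
\|M\circ\hS-M\circ\Sigma\|
\]
multiply the size of the mask by powers of $\log p$, and leave the true order open. For Gaussian data we determine the worst case expected error over $\norm{\Sigma}\le1$, up to absolute constants, for every mask and every $n$. For a 0-1 mask with $m$ ones per row, the required sample size is of order $m+\log p$ rather than $m\log p$. We also prove a dimension-free upper bound for the subgaussian matrix-variate model, where the observations are dependent. The proofs combine a conditioning argument with an exchange inequality, which moves the randomness of a Gaussian matrix from its coefficients to its input vector. The same two tools show that every centered $d\times d$ Gaussian matrix satisfies $\E\norm{W}\le C\sigma(W)+v(W)(\log d)^{1/2+o(1)}$, with the parameters of Bandeira, Boedihardjo and van Handel. This lowers their exponent $3/2$ to the optimal value $1/2$.
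\end{abstract}

\section{Introduction}
This paper is concerned with estimating a prescribed part of a large covariance matrix. In time series, spatial statistics and data assimilation, the number of observations is often far below the number of variables, but one knows which pairs of variables can be strongly correlated. One then keeps these entries of the sample covariance and damps the others; see \cite{BL08,FB07,CZZ10}.

For a symmetric matrix $M\in\R^{p\times p}$, the masked estimator has entries $(M\circ\hS)_{ij}=M_{ij}\hS_{ij}$. Its error is the sum of a deterministic bias $M\circ\Sigma-\Sigma$ and the random matrix
\begin{equation}\label{eq:error}
M\circ(\hS-\Sigma).
\end{equation}
Levina and Vershynin \cite{LV12} began the study of \eqref{eq:error} for an arbitrary mask. Write $\norm{M}_{1,2}$ for the largest Euclidean norm of a column. For $n$ independent Gaussian observations they proved
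\begin{equation}\label{eq:LV}
\E\|M\circ(\hS-\Sigma)\|\le C\norm{\Sigma}\log^3(2p)\Big(\frac{\norm{M}_{1,2}}{\sqrt n}+\frac{\norm{M}}{n}\Big).
\end{equation}
With $\delta=\max_j\Sigma_{jj}/\norm{\Sigma}$ and $p\ge3$, Chen, Gittens and Tropp \cite{CGT12} improved the right side to
\begin{equation}\label{eq:CGT}
C\norm{\Sigma}\Big(\sqrt{\frac{\delta\norm{M}_{1,2}^2\log p}{n}}+\frac{\delta\norm{M}\log p\,\log(np)}{n}\Big).
\end{equation}
Some logarithm is needed, as $M=I$ shows. Yet for a mask with $m$ ones per row and $\delta\asymp1$, \eqref{eq:CGT} requires at least $m\log p$ observations, while $m+\log p$ suffice for banded tapers \cite{CZZ10}. The problem that we settle is to find the correct order of \eqref{eq:error} for an arbitrary mask.

\subsection{Our approach and contributions}
Our approach resembles the conditioning argument that Zhou \cite[Section~4.2]{Zhou20} developed for matrix-variate data with missing values. She freezes one of two sources of randomness, which leaves a form in independent variables whose coefficients are sums of Kronecker products. These coefficients obey a deterministic operator norm bound, which does not see the correlations in the data, and a random Frobenius norm bound. The Hanson--Wright inequality and a net then complete her argument.

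For \eqref{eq:error}, we freeze a decoupled copy of the data. We cannot finish with a net, because a net of the sphere has $e^{cp}$ points and we allow $n\ll p$. Instead we use Theorem~\ref{thm:exchange}, which bounds the norm of a Gaussian matrix $W$ through the covariance of $Wh$ for a single random vector $h$.

Our results are as follows: {\bf [a]} a dimension-free bound on \eqref{eq:error} for subgaussian matrix-variate data (Theorem~\ref{thm:main}); {\bf [b]} matching upper and lower bounds on the worst case Gaussian error for every mask (Theorem~\ref{thm:exact}); {\bf [c]} an example showing that the product $m\log p$ can be necessary for general subgaussian vectors (Proposition~\ref{prop:example}); {\bf [d]} the order of the norm of any Gaussian matrix with independent rows (Corollary~\ref{coro:rows}), and the optimal exponent of the logarithm for general Gaussian matrices (Theorem~\ref{thm:general}).

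{\bf Organization.} Section~\ref{sec:model} gives the model and the standard facts that we use. Section~\ref{sec:main} states the results. Section~\ref{sec:cond} carries out the conditioning argument and proves Theorem~\ref{thm:main}. The other theorems are proved in Section~\ref{sec:proofs}. Two auxiliary proofs are in the appendix.

\subsection{Related work}
Sharp bounds on \eqref{eq:error} are known for special masks. Banded tapers are treated in \cite{CZZ10} by reduction to small diagonal blocks, and \cite{ACSW24} extends this theory to covariance operators. For the all-ones mask, Koltchinskii and Lounici \cite{KL17} showed that the error is governed by the effective rank of $\Sigma$. Masked estimators have also been studied for Toeplitz covariances \cite{KR17} and for quantized data \cite{DMR22}. In \cite{Zhou20} the mask is random and acts on the data, and the error \eqref{eq:error} is not considered.

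For Gaussian matrices with independent entries, the additive role of the logarithm was found by Bandeira and van Handel \cite{BvH16}, and the exact order of the norm by Lata{\l}a, van Handel and Youssef \cite{LHY18}. For correlated entries, the noncommutative Khintchine inequality was improved in \cite{Tropp18,BB21,BBH23}; see \cite{BLNH25} for matrix chaoses. These results can be applied to \eqref{eq:error} after decoupling, but they carry higher powers of the logarithm of the ambient dimension. The Hanson--Wright inequality in Banach spaces \cite{BMM26} controls the tails of a Gaussian chaos in terms of expected norms, which still have to be computed.

Three ideas are borrowed. Decoupling was applied to \eqref{eq:error} in \cite{LV12}. The proof of Theorem~\ref{thm:general} squares the matrix, decouples and iterates, as Bandeira and Boedihardjo \cite{BB21} do. The proof of Theorem~\ref{thm:exchange} draws a hidden vector first and then reads the joint law in the opposite order, which is the planting device familiar from random constraint satisfaction \cite{ACO08}. We have not seen that inequality, or this use of planting, elsewhere.

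\subsection{Definitions and notations}
We write $|x|$ for the Euclidean norm, and $\norm{B}$ and $\norm{B}_F$ for the operator and Frobenius norms. For a random matrix or vector, $\norm{W}_{L_q}=(\E\norm{W}^q)^{1/q}$. Let $\offd(B)=B-\diag(B)$. The symbols $g,g',h,h'$ denote independent standard Gaussian vectors, and $G,G'$ denote independent $p\times n$ standard Gaussian matrices. The nonincreasing rearrangement of $(a_i)$ is $(a_i^*)$, and $\ell_i=\log(ei)$. The letters $C,c$ stand for positive absolute constants, and $a\asymp b$ means $ca\le b\le Ca$.

\section{The model and the method}\label{sec:model}
\begin{definition}[Matrix-variate model]\label{def:model}
Let $\Sigma\in\R^{p\times p}$ and $A\in\R^{n\times n}$ be nonzero and positive semidefinite. Let $Z\in\R^{p\times n}$ have independent entries with $\E Z_{ij}=0$, $\E Z_{ij}^2=1$ and $\E\exp(Z_{ij}^2/K^2)\le2$. Set
\[
X=\Sigma^{1/2}ZA^{1/2},\qquad \hS=XX^T/\tr(A),\qquad n_1=\frac{\tr(A)^2}{\norm{A}_F^2},\qquad n_2=\frac{\tr(A)}{\norm{A}}.
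\]
\end{definition}
Then $\E\hS=\Sigma$ and $n_2\le n_1$. Independent observations correspond to $A=I_n$, where $n_1=n_2=n$.

\begin{definition}[Local parameters]\label{def:local}
Let $\pi_j=\Sigma_{jj}/\norm{\Sigma}$, $\Pi=\diag(\pi_1,\dots,\pi_p)$ and $r=\sum_j\pi_j$. Let $D_i=\diag(M_{i1},\dots,M_{ip})$, and put
\[
\alpha^2=\max_i\frac{\tr(D_i\Sigma D_i)}{\norm{\Sigma}},\qquad
\mu^2=\max_i\frac{\norm{D_i\Sigma D_i}}{\norm{\Sigma}},\qquad
\beta=\|\Pi^{1/2}M\Pi^{1/2}\|.
\]
\end{definition}
Here $r\in[1,p]$ is the effective rank of $\Sigma$, and $D_i\Sigma D_i$ is the covariance of one observation as seen through row $i$ of the mask. Note that $\alpha^2=\max_i\sum_jM_{ij}^2\pi_j$ and $\mu\le\min(\alpha,\max_{i,j}|M_{ij}|)$.

\subsection{Preliminary results}
We use four standard facts.

{\bf (P1) Gaussian concentration \cite{LT91}.} If $f$ is $\lambda$-Lipschitz, then $\P(f(g)>\E f(g)+\lambda s)\le e^{-s^2/2}$ for $s>0$, and $\E f(g)$ exceeds the median of $f(g)$ by at most $\lambda/2$. In particular $\norm{Bg}_{L_q}\le\norm{B}_F+C\sqrt q\norm{B}$ for $q\ge1$.

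{\bf (P2) Anderson's inequality \cite{And55}.} If $\xi$ is a centered Gaussian vector with $\cov(\xi)\succeq I$ and $f$ is a seminorm, then $\P(f(g)\ge t)\le\P(f(\xi)\ge t)$ for all $t$.

{\bf (P3) Comparison \cite[Lemmas 4.6 and 6.3]{LT91}.} Let $(\eta_s)$ be independent and integrable, and let $(\xi_s)$ be independent and symmetric. Suppose $\P(|\eta_s|>t)\le\lambda\P(|\xi_s|>t)$ for some $\lambda\ge1$ and all $s$ and $t>0$. Then $\norm{\sum_s(\eta_s-\E\eta_s)H_s}_{L_q}\le2\lambda\norm{\sum_s\xi_sH_s}_{L_q}$ for all matrices $H_s$ and $q\ge1$.

{\bf (P4) Noncommutative Khintchine inequality \cite[Theorem 4.1.1]{Tropp15}.} For a centered Gaussian matrix $W\in\R^{d_1\times d_2}$, let $\sigma(W)^2=\max(\|\E WW^T\|,\|\E W^TW\|)$. Then $\E\norm{W}\le\sigma(W)\sqrt{2\log(d_1+d_2)}$.

\section{The main theorems}\label{sec:main}
\begin{theorem}[Dimension-free bound]\label{thm:main}
Consider the model in Definition~\ref{def:model} and any symmetric $M$. Let $t\ge1$ and $\ell=\log(er)+t$. With probability at least $1-e^{-t}$,
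\begin{equation}\label{eq:main}
\|M\circ(\hS-\Sigma)\|\le CK^2\norm{\Sigma}\Big(\frac{\alpha+\mu\sqrt\ell}{\sqrt{n_1}}+\frac{\beta+\alpha\sqrt\ell+\mu\ell}{n_2}\Big).
\end{equation}
The same bound with $t=1$ holds for the expectation.
\end{theorem}

\noindent{\bf Remarks.} Take $A=I_n$, $t=1$ and $n\ge\log(er)$. Then the bracket in \eqref{eq:main} is of order
\[
\frac{\alpha+\mu\sqrt{\log(er)}}{\sqrt n}+\frac{\beta}{n},\qquad\text{where }\ \mu\le\alpha\le\sqrt\delta\norm{M}_{1,2},\quad\beta\le\delta\norm{M}.
\]
Compared with \eqref{eq:CGT}, both logarithms disappear from the second term. In the first term, the logarithm multiplies $\mu$ in place of $\alpha$, and it involves $r$ in place of $p$.

\begin{corollary}\label{coro:local}
Suppose also that $|M_{ij}|\le1$, and let $r_M=\max_i\sum_j|M_{ij}|\pi_j$. With probability at least $1-e^{-t}$,
\[
\|M\circ(\hS-\Sigma)\|\le CK^2\norm{\Sigma}(\sqrt x+x),\qquad\text{where }\ x=\frac{r_M+\log(er)+t}{n_2}.
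\]
\end{corollary}
Indeed $\mu\le1$ and $\alpha^2\le r_M$. Moreover $\beta$ is the spectral radius of $M\Pi$, whose absolute row sums are at most $r_M$. For the all-ones mask $r_M=r$, and we recover the upper bound of \cite{KL17}. For a banded taper we recover the rate of \cite{CZZ10}.

\subsection{The exact order of the error}
\begin{theorem}[Two-sided bound for every mask]\label{thm:exact}
Let $A=I_n$ and let $Z$ be Gaussian. For a symmetric $M$, let $a_i=(\sum_jM_{ij}^2)^{1/2}$ and $b_i=\max_j|M_{ij}|$. Then for all $n,p\ge1$,
\begin{equation}\label{eq:exact}
\sup_{\norm{\Sigma}\le1}\E\|M\circ(\hS-\Sigma)\|\asymp
\frac1n\Big(\norm{M}+\max_i a_i^*\big(\sqrt n+\sqrt{\ell_i}\big)+\max_i b_i^*\big(\sqrt{n\ell_i}+\ell_i\big)\Big).
\end{equation}
The lower bound holds at $\Sigma=I_p$.
\end{theorem}

\noindent{\bf Implications.} Let $M$ be a 0-1 mask with no zero row, and let $m$ be the largest number of ones in a row. Then $a_1^*=\sqrt m$, $b_p^*=1$ and $\norm{M}\le m$. Hence the sample size needed for a worst case error $\varepsilon\le1$ is
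\[
n\asymp\varepsilon^{-2}(m+\log p),
\]
whatever the pattern of the mask. This additive form fails if one only assumes that the observations are subgaussian vectors.

\begin{proposition}\label{prop:example}
Let $m\ge4$ be a power of two and let $p=2mk$. There are a symmetric 0-1 mask with at most $m$ ones per row, and a centered random vector $x$ with $\E xx^T=I_p$ and $\E e^{\langle x,u\rangle}\le e^{|u|^2}$ for all $u$, with the following property. For $n\ge\ell_k$, the sample covariance of $n$ independent copies of $x$ satisfies $\E\|M\circ(\hS-I_p)\|\ge c\sqrt{m\ell_k/n}$.
\end{proposition}

\subsection{Operator norm bounds for Gaussian matrices}
Every centered Gaussian matrix in $\R^{d_1\times d_2}$ can be written as $W=W(g)=\sum_{k=1}^Ng_kB_k$. For $y\in\R^{d_2}$ let
\begin{equation}\label{eq:Y}
Y(y)=[B_1y,\dots,B_Ny]\in\R^{d_1\times N}.
\end{equation}
Then $W(g)y=Y(y)g$, so $\norm{Y(y)}^2=\norm{\cov(Wy)}$ and $\norm{Y(y)}_F^2=\E|Wy|^2$.

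\begin{theorem}[Exchange inequality]\label{thm:exchange}
Let $\sigma^2=\|\E W^TW\|$. Then
\begin{equation}\label{eq:exchange}
\E\norm{W}\le3\sigma+13\,\E\norm{Y(h)}.
\end{equation}
Moreover, $\norm{W}_{L_q}\le C(\sigma+\norm{Y(h)}_{L_q})$ for all $q\ge1$.
\end{theorem}

\begin{corollary}\label{coro:rows}
If $W$ has independent rows $W_i\sim N(0,C_i)$, then
$\E\norm{W}\asymp\norm{\sum_iC_i}^{1/2}+\E\max_i|W_i|$.
\end{corollary}
For diagonal $C_i$ this is the operator norm theorem of \cite{LHY18}. Now allow arbitrary correlations, and let $v(W)^2$ be the operator norm of the $d_1d_2\times d_1d_2$ covariance matrix of the entries of $W$.

\begin{theorem}[General Gaussian matrices]\label{thm:general}
If $d=d_1+d_2\ge3$, then
\[
\E\norm{W}\le C\sigma(W)+Cv(W)\sqrt{\log d}\;\exp\big(C\sqrt{\log\log d}\big).
\]
\end{theorem}

\noindent{\bf Discussions.} The results of \cite{BBH23} give $\E\norm{W}\le C(\sigma(W)+v(W)(\log d)^\gamma)$ with $\gamma=3/2$. By Theorem~\ref{thm:general}, this holds for every $\gamma>1/2$, with a constant depending on $\gamma$. It fails for $\gamma<1/2$, as $W=\diag(g)$ shows. We do not reach the endpoint $\gamma=1/2$. We also do not obtain the sharp leading constant that \cite{BBH23} derives from free probability.

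\section{Masked quadratic forms}\label{sec:cond}
In this section we prove Theorem~\ref{thm:main}, using Theorem~\ref{thm:exchange}. By homogeneity, assume $\norm{\Sigma}=1$, so that $\pi_j=\Sigma_{jj}$. We first create two independent sources of randomness. The following routine lemma is proved in Appendix~\ref{app:decouple}.

\begin{lemma}[Decoupling]\label{lemma:decouple}
Let $W_\diamond=M\circ(\Sigma^{1/2}GAG'^T\Sigma^{1/2})$. For all $q\ge1$,
\[
\tr(A)\,\|M\circ(\hS-\Sigma)\|_{L_q}\le CK^2\norm{W_\diamond}_{L_q}.
\]
\end{lemma}

\subsection{Deterministic bounds on Kronecker sums}
Let $c_1,\dots,c_p$ be the columns of $\Sigma^{1/2}$. For a matrix $V$ with rows $v_1,\dots,v_p$, define
\[
\rho(V)=\|\Sigma\circ VV^T\|^{1/2}=\Big\|\sum_i(c_ic_i^T)\otimes(v_iv_i^T)\Big\|^{1/2}.
\]
Both expressions equal the operator norm of the matrix with rows $c_i\otimes v_i$. Hence $\rho$ is a seminorm. The next lemma plays the part of the operator and Frobenius norm bounds in \cite{Zhou20}.

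\begin{lemma}\label{lemma:kron}
We have $\rho(V)\le\max_i|v_i|$. For $q\ge2$ we also have $\rho(V)\le2(\sum_i\pi_i|v_i|^q)^{1/q}$.
\end{lemma}
\begin{proof}
The first bound follows from $v_iv_i^T\preceq|v_i|^2I$ and $\sum_ic_ic_i^T=\Sigma\preceq I$. Taking the trace gives $\rho(V)^2\le\sum_i\pi_i|v_i|^2$. Let $\tau^q=\sum_i\pi_i|v_i|^q$; by the trace bound we may assume $\tau>0$. The rows with $|v_i|\le\tau$ contribute at most $\tau$ to $\rho(V)$ by the first bound. The remaining rows contribute at most $(\tau^{2-q}\sum_i\pi_i|v_i|^q)^{1/2}=\tau$ by the trace bound.
\end{proof}

\begin{lemma}\label{lemma:corr}
Let $x_1,\dots,x_p\in\R^n$ be the rows of $\Sigma^{1/2}G$, and let $F_1,\dots,F_p\in\R^{d\times n}$ be fixed. Let $W$ have rows $F_ix_i$ and let $V$ have rows $F_i^Th$. Then for $q\ge1$,
\[
\norm{W}_{L_q}\le C\Big(\Big\|\sum_i\pi_iF_iF_i^T\Big\|^{1/2}+\norm{\rho(V)}_{L_q}\Big).
\]
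\end{lemma}
\begin{proof}
Since $\E x_ix_j^T=\Sigma_{ij}I_n$, we have $\E W^TW=\sum_i\pi_iF_iF_i^T$ and $\cov(Wh\mid h)=\Sigma\circ VV^T$. Apply Theorem~\ref{thm:exchange}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\noindent{\bf Part I.} Condition on $U=\Sigma^{1/2}G'A$. Row $i$ of $W_\diamond$ is $D_iUx_i$, so Lemma~\ref{lemma:corr} applies with $F_i=D_iU$. Let $u_j$ be the rows of $U$ and let $w_j$ be the columns of $\Pi^{1/2}M$. The $(j,k)$ entry of $\sum_i\pi_iF_iF_i^T$ is
\[
\sum_i\pi_iM_{ij}M_{ik}\langle u_j,u_k\rangle=\langle w_j\otimes u_j,\,w_k\otimes u_k\rangle.
\]
So this matrix equals $W'W'^T$, where $W'$ has rows $w_j\otimes u_j$. Taking the $L_q$ norm over $U$, we obtain
\begin{equation}\label{eq:partI}
\norm{W_\diamond}_{L_q}\le C\big(\norm{W'}_{L_q}+\norm{\rho(V)}_{L_q}\big),\qquad v_i=AG'^T\Sigma^{1/2}D_ih.
\end{equation}

\noindent{\bf Part II.} The matrix $W'$ depends on the frozen data only, and it is again of the form in Lemma~\ref{lemma:corr}. Its rows are $(w_j\otimes A)x_j'$, where $x_j'$ are the rows of $\Sigma^{1/2}G'$. Furthermore,
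\[
\sum_j\pi_j(w_j\otimes A)(w_j\otimes A)^T=(\Pi^{1/2}M\Pi^{1/2})^2\otimes A^2.
\]
Let $V'$ have rows $v_j'=(w_j\otimes A)^Th'$. By Lemma~\ref{lemma:corr} and \eqref{eq:partI}, for all $q\ge1$,
\begin{equation}\label{eq:master}
\norm{W_\diamond}_{L_q}\le C\big(\beta\norm{A}+\norm{\rho(V)}_{L_q}+\norm{\rho(V')}_{L_q}\big).
\end{equation}
The individual rows of $V$ and $V'$ have the laws
\begin{equation}\label{eq:laws}
v_i\sim|\Sigma^{1/2}D_ih|\,Ag,\qquad v_j'\sim|w_j|\,Ag.
\end{equation}

\noindent{\bf Putting things together.} We have $|w_i|=\|\Sigma^{1/2}D_i\|_F\le\alpha$ and $\|\Sigma^{1/2}D_i\|\le\mu$. By \eqref{eq:laws} and (P1), every row of $V$ and $V'$ has $L_q$ norm at most $C\tau_q$, where
\[
\tau_q=(\norm{A}_F+\sqrt q\norm{A})(\alpha+\sqrt q\,\mu).
\]
Take $q=\ell\ge2$, so that $r^{1/q}\le e$. Lemma~\ref{lemma:kron} gives
\[
\norm{\rho(V)}_{L_q}\le2\Big(\sum_i\pi_i\E|v_i|^q\Big)^{1/q}\le Cr^{1/q}\tau_q\le Ce\,\tau_q,
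\]
and the same holds for $V'$. By \eqref{eq:master} and Lemma~\ref{lemma:decouple}, the $L_q$ norm of the error is at most $CK^2(\beta\norm{A}+\tau_q)/\tr(A)$. This is the right side of \eqref{eq:main}. The bound on the expectation follows, and Markov's inequality gives the tail bound.\qed

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:exchange} and Corollary~\ref{coro:rows}}
Let $a=3\,\E\norm{Y(h)}$. We may assume $a>0$, since otherwise $W=0$. Define
\[
\KK_0=\{y:\norm{Y(y)}<a\},\qquad \KK=3\KK_0,\qquad\theta=\frac1{18a^2},\qquad Q(y)=I_N-\theta Y(y)^TY(y).
\]
By Markov's inequality, $\P(h\in\KK_0)\ge2/3$. On $\KK$ we have $\theta\norm{Y(y)}^2\le1/2$, and so $I/2\preceq Q(y)\preceq I$.

\noindent{\bf Step 1: a planted pair.} Let $\phi$ have the law of $h$ conditioned on $\KK$. Given $\phi$, let $\xi\sim N(0,Q(\phi)^{-1})$. Then
\begin{equation}\label{eq:prior}
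\P(\phi\notin\KK_0)\le1/3.
\end{equation}
Since $\xi^TQ(y)\xi=|\xi|^2-\theta|W(\xi)y|^2$, the conditional density of $\phi$ given $\xi$ is proportional to $\mathbf 1_{\KK}(y)e^{\psi(y)}$, where
\[
\psi(y)=-\frac12|y|^2+\frac\theta2|W(\xi)y|^2+\frac12\log\det Q(y).
\]

\noindent{\bf Step 2: curvature.} Fix $y\in\KK$ and a unit vector $u$, and let dots denote derivatives in the direction $u$. Put $E=Y(u)$, so that $\norm{E}_F\le\sigma$. Then $\dot Q=-\theta(E^TY(y)+Y(y)^TE)$ and $\ddot Q=-2\theta E^TE$. In particular, $\|\dot Q\|_F^2\le4\theta^2\norm{Y(y)}^2\sigma^2\le2\theta\sigma^2$. As $\|Q^{-1}\|\le2$, the second derivative of $\frac12\log\det Q$ is
\[
\frac12\tr(Q^{-1}\ddot Q)-\frac12\|Q^{-1/2}\dot QQ^{-1/2}\|_F^2\ge-2\theta\sigma^2-4\theta\sigma^2.
\]
Therefore, everywhere on $\KK$,
\begin{equation}\label{eq:curv}
\ddot\psi\ge\theta\big(|W(\xi)u|^2-t^2\big),\qquad\text{where }\ t^2=18a^2+6\sigma^2.
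\end{equation}

\noindent{\bf Step 3: a large norm pushes $\phi$ out of $\KK_0$.} Fix $\xi$ with $\norm{W(\xi)}\ge t$, and choose a unit vector $u$ with $|W(\xi)u|\ge t$. Then $Y(u)\ne0$, because $Y(u)\xi=W(\xi)u$. Put $z=2au/\norm{Y(u)}$. The sets $\KK_0$, $\KK_0+z$ and $\KK_0-z$ are disjoint and lie in the convex set $\KK$. By \eqref{eq:curv}, $\psi$ is convex on every segment in $\KK$ parallel to $z$. Hence
\[
e^{\psi(y+z)}+e^{\psi(y-z)}\ge2e^{\psi(y)}\qquad\text{for all }y\in\KK_0.
\]
Integration over $\KK_0$ gives $\P(\phi\in\KK_0\mid\xi)\le1/3$. Together with \eqref{eq:prior}, this yields
\[
\tfrac23\,\P(\norm{W(\xi)}\ge t)\le\P(\phi\notin\KK_0)\le\tfrac13.
\]

\noindent{\bf Step 4: removing the planted vector.} Given $\phi$, we have $\cov(\xi)\succeq I$. So (P2) implies $\P(\norm{W(g)}\ge t)\le1/2$, and the median of $\norm{W}$ is at most $t$. The Lipschitz constant of $g\mapsto\norm{W(g)}$ is
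\[
\lambda=\max_{|x|=|y|=|s|=1}x^TY(y)s\le\sigma.
\]
By (P1), $\E\norm{W}\le t+\sigma/2\le\sqrt{162}\,\E\norm{Y(h)}+(\sqrt6+1/2)\sigma$, which proves \eqref{eq:exchange}.

By (P1) again, $\norm{W}_{L_q}\le\E\norm{W}+C\sqrt q\lambda$. For the maximizing $x$ and $s$, the variable $x^TY(h)s$ is $N(0,\lambda^2)$. Hence $\sqrt q\lambda\le C\norm{Y(h)}_{L_q}$, and the moment bound follows.\qed

\begin{proof}[Proof of Corollary~\ref{coro:rows}]
Here $\E W^TW=\sum_iC_i$. The matrix $\cov(Wy)$ is diagonal, so $\norm{Y(h)}=\max_i|C_i^{1/2}h|$. The Gaussian correlation inequality \cite{Roy14} states that symmetric convex sets are positively correlated under a centered Gaussian law. It gives $\P(\norm{Y(h)}\le s)\ge\prod_i\P(|W_i|\le s)$, and so $\E\norm{Y(h)}\le\E\max_i|W_i|$. The upper bound now follows from \eqref{eq:exchange}. For the lower bound, $\norm{W}\ge\max_i|W_i|$, and $\E|Wy|\ge\sqrt{2/\pi}\,(\sum_iy^TC_iy)^{1/2}$ by Jensen's inequality.
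\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
Let $\mathcal R$ denote the bracket in \eqref{eq:exact}.

\noindent{\bf Upper bound.} We may assume $\norm{\Sigma}=1$. Use Lemma~\ref{lemma:decouple} and \eqref{eq:master} with $q=1$, the first bound in Lemma~\ref{lemma:kron}, and $\beta\le\norm{M}$. They give
\[
n\,\E\|M\circ(\hS-\Sigma)\|\le C\big(\norm{M}+\E\max_i|v_i|+\E\max_i|v_i'|\big).
\]
Now $|w_i|=\|\Sigma^{1/2}D_i\|_F\le a_i$ and $\|\Sigma^{1/2}D_i\|\le b_i$. By \eqref{eq:laws} and (P1),
\[
|v_i|\le(a_i+b_i\zeta_i)(\sqrt n+\zeta_i'),\qquad|v_i'|\le a_i(\sqrt n+\zeta_i''),
\]
where each of the nonnegative variables $\zeta_i,\zeta_i',\zeta_i''$ exceeds $s$ with probability at most $e^{-s^2/2}$. For any such family, in any order, a union bound gives $\P(\max_i\zeta_i^2/\ell_i>s)\le\sum_i(ei)^{-s/2}$. Hence $\E\max_i\zeta_i^2/\ell_i\le C$. Expand the products. Order the indices by decreasing $a_i$ in the terms containing $a_i$, and by decreasing $b_i$ in the others, where we use $2\zeta_i\zeta_i'\le\zeta_i^2+\zeta_i'^2$. Each term has expected maximum at most $C\mathcal R$.

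\noindent{\bf Lower bound.} Let $\Sigma=I_p$ and $\Delta=M\circ(GG^T-nI_p)$. Here $W_\diamond=M\circ GG'^T$. For $I\subset\{1,\dots,p\}$, the $I\times I^c$ blocks of $W_\diamond$ and $\Delta$ have the same law. Averaging over a uniformly random $I$ gives $\E\norm{\offd(W_\diamond)}\le4\E\norm{\Delta}$. By polarization, $\diag(W_\diamond)$ is half the difference of two copies of $\diag(\Delta)$. Thus $\E\norm{W_\diamond}\le5\E\norm{\Delta}$, and it suffices to bound each term of $\mathcal R$ by $C\E\norm{W_\diamond}$. Let $G_i,G_j'$ denote the rows of $G,G'$.

(i) Let $z$ be a unit vector with $|z^TMz|=\norm{M}$. Put $x_i=z_i\operatorname{sign}(G_{i1})$ and $y_j=z_j\operatorname{sign}(G'_{j1})$. Then $\E\,x^TW_\diamond y=\frac2\pi z^TMz$, so $\E\norm{W_\diamond}\ge\frac2\pi\norm{M}$.

(ii) Given $G$, row $i$ of $W_\diamond$ has the law of $|G_i|D_ih$, whose expected length is at least $\sqrt{2/\pi}\,a_i|G_i|$. Hence, for every $k$,
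\[
\E\norm{W_\diamond}\ge c\,\E\max_ia_i|G_i|\ge c\,a_k^*\,\E\max_{i\le k}|G_i|\ge c'a_k^*\big(\sqrt n+\sqrt{\ell_k}\big).
\]

(iii) Fix $k$. Choose $k$ rows, and in each of them an entry with $|M_{ij}|\ge b_k^*$. Suppose first that some column contains at least $\sqrt k$ chosen entries. Then $a_1^*\ge k^{1/4}b_k^*\ge c\,\ell_kb_k^*$ by symmetry of $M$, and (ii) gives $\E\norm{W_\diamond}\ge cb_k^*\sqrt n\,\ell_k$, which is enough.

Otherwise at least $\sqrt k$ chosen entries lie in distinct rows and distinct columns. The corresponding inner products $\langle G_i,G_j'\rangle$ are independent. Each is $|G_j'|$ times an independent standard normal, so by Jensen's inequality their expected maximum modulus is at least $c\sqrt{n\ell_k}$. Conditioning on the first coordinates, it is also at least $\E\max|G_{i1}G'_{j1}|\ge c\,\ell_k$, because $\P(|G_{i1}G'_{j1}|>s)\ge ce^{-2s}$. Hence $\E\norm{W_\diamond}\ge cb_k^*(\sqrt{n\ell_k}+\ell_k)$.\qed

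\subsection{Proof of Theorem~\ref{thm:general}}
For a real array $T$ with three indices, let $T_j(y)$ be the matrix obtained by contracting index $j$ with the vector $y$. Set
\[
\sigma_j(T)=\max_{|y|=1}\norm{T_j(y)}_F,\qquad N_j(T)=\E\norm{T_j(g)}.
\]
Thus $\sigma_j(T)$ is the operator norm of $T$ viewed as a matrix with row index $j$ and the other two as column index. For $T_{kab}=(B_k)_{ab}$ we have $\sigma_1=v(W)$, $\max(\sigma_2,\sigma_3)=\sigma(W)$ and $N_1=\E\norm{W}$. Since the indices may be permuted, Theorem~\ref{thm:exchange} and (P4) give, for $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{eq:legs}
N_i\le3\sigma_j+13N_j,\qquad N_j\le\max(\sigma_i,\sigma_k)\sqrt{2\log(n_{(i)}+n_{(k)})},
\end{equation}
where $n_{(i)}$ is the number of values of index $i$.

Fix $D=d^2$ and $L=\log(2D)$. Call $T$ \emph{$(s,w)$-admissible} if each index takes at most $D$ values, $\max_j\sigma_j(T)\le s$ and $\sqrt L\min_j\sigma_j(T)\le w$. Define
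\[
\Lambda(s,w)=s+w+\sup\big\{\max_jN_j(T):T\text{ is $(s,w)$-admissible}\big\},\qquad f(x)=\Lambda(1,x).
\]
The function $\Lambda$ is nondecreasing in both variables and homogeneous of degree one. By \eqref{eq:legs},
\begin{equation}\label{eq:apriori}
1+x\le f(x)\le x+3\sqrt L.
\end{equation}

\begin{lemma}\label{lemma:rec}
For all $x>0$ we have $f(x)^2\le C\Lambda(1+x,xf(x))$.
\end{lemma}
\begin{proof}
Put $\Lambda'=\Lambda(1+x,xf(x))$, and note that $\Lambda'\ge(1+x)^2$. Let $T$ be $(1,x)$-admissible. Order the indices so that $v:=\sigma_1(T)\le x/\sqrt L$, and write $T_{kab}=(B_k)_{ab}$. By \eqref{eq:legs}, it suffices to prove $N_3(T)^2\le C\Lambda'$.

Let $Y=Y(g)$ and $Y'=Y(g')$ as in \eqref{eq:Y}, so that $N_3(T)=\E\norm{Y}$ and $\|\E YY^T\|=\sigma_2(T)^2\le1$. Rotating $(g,g')$ by $\pi/4$ shows that $YY^T-Y'Y'^T$ has the law of $YY'^T+Y'Y^T$. By Jensen's inequality,
\begin{equation}\label{eq:square}
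N_3(T)^2\le1+\E\|YY^T-Y'Y'^T\|\le1+2\,\E\|YY'^T\|.
\end{equation}
Condition on $g'$. Then $(YY'^T)_{aa'}=\sum_bT'_{aa'b}\,g_b$, where
\[
T'_{aa'b}=\sum_{b'}R_{aba'b'}\,g'_{b'},\qquad R_{aba'b'}=\sum_k(B_k)_{ab}(B_k)_{a'b'}.
\]
Each index of $T'$ takes at most $D$ values. We bound its three parameters, labeled by the index.

As a matrix with row index $a'$, the array $T'$ is the product of $Y'$ and a matrix of norm $v$. So $\sigma_{a'}(T')\le v\norm{Y'}$. Since $N_3(T)\le\min(f(x),\sqrt{2L})$, we get
\begin{equation}\label{eq:small}
\sqrt L\,\E\sigma_{a'}(T')\le xf(x),\qquad\E\sigma_{a'}(T')\le\sqrt2\,x.
\end{equation}
For the other two parameters we need two facts on $R$. First, contracting any single index of $R$ with a unit vector gives an array of Frobenius norm at most $v$. Indeed, the result is the product of a matrix of Frobenius norm at most $1$ and a matrix of operator norm $v$. Second,
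\begin{equation}\label{eq:kron2}
\Big\|\sum_kB_k\otimes B_k^T\Big\|\le1,\qquad\Big\|\sum_kB_k\otimes B_k\Big\|\le1.
\end{equation}
This follows from $\norm{\sum P_kQ_k}^2\le\|\sum P_kP_k^T\|\,\|\sum Q_k^TQ_k\|$, with $P_k=B_k\otimes I$ and $Q_k=I\otimes B_k^T$ or $I\otimes B_k$.

Now view $R$ as an array $S$ with the three indices $b'$, $a$ and $(b,a')$. Then $\E\sigma_a(T')=N_1(S)$. The two facts give $\sigma_1(S),\sigma_2(S)\le v$ and $\sigma_3(S)\le1$. Applying \eqref{eq:legs} with $j=3$,
\[
\E\sigma_a(T')\le3+13v\sqrt{2L}\le3+19x.
\]
The indices $b'$, $b$, $(a,a')$ and the second bound in \eqref{eq:kron2} give the same estimate for $\E\sigma_b(T')$.

Let $s'$ be the largest of the three parameters of $T'$ and let $w'=\sqrt L\sigma_{a'}(T')$. We have shown that $\E s'\le40(1+x)$ and $\E w'\le xf(x)$. By monotonicity and homogeneity,
\[
\E\big(\|YY'^T\|\bigm|g'\big)\le\Lambda(s',w')\le\Big(\frac{s'}{1+x}+\frac{w'}{xf(x)}\Big)\Lambda'.
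\]
Hence $\E\|YY'^T\|\le41\Lambda'$, and \eqref{eq:square} completes the proof.
\end{proof}

It remains to solve the recursion. By homogeneity, $\Lambda(1+x,xf(x))=(1+x)f\big(xf(x)/(1+x)\big)$. So there is an absolute constant $\kappa\ge2$ such that
\begin{equation}\label{eq:two}
f(x)^2\le\kappa xf(f(x))\ \text{ for }x\ge1,\qquad f(x)^2\le\kappa f(xf(x))\ \text{ for }0<x\le1.
\end{equation}

\noindent{\bf Step 1: a bound on $\Gamma=f(1)$.} Let $x_0=1$, $x_{j+1}=f(x_j)$ and $\gamma_j=x_{j+1}/x_j$. The first inequality in \eqref{eq:two} reads $\gamma_j\le\kappa\gamma_{j+1}$. Suppose $\Gamma=\gamma_0\ge\kappa^{k+1}$ for an integer $k\ge0$. Then $\gamma_j\ge\kappa^{k+1-j}$ for all $j$, so $x_k\ge\kappa^{k^2/2}$ and $x_{k+1}\ge2x_k$. The latter and \eqref{eq:apriori} force $x_k\le3\sqrt L$. Hence $k^2\le C\log(eL)$, and
\[
2\le\Gamma\le\exp\big(C\sqrt{\log(eL)}\big).
\]

\noindent{\bf Step 2: $f(\Gamma^{-4})\le\kappa^2$.} Suppose not. Let $y_0=\Gamma^{-4}$, $y_{j+1}=y_jf(y_j)$ and $z_j=f(y_j)/\kappa$. Then $z_j\ge z_0>\kappa$ for all $j$, and $y_j$ increases to infinity. Let $J$ be the last index with $y_J\le1$. The second inequality in \eqref{eq:two} gives $z_j^2\le z_{j+1}$ for $j<J$. Also $f(y_j)=\kappa z_j\le z_j^2$ and $z_J\le\Gamma$. Therefore
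\[
y_{J+1}\le y_0\prod_{j\le J}z_j^2\le y_0z_J^4\le1,
\]
which contradicts the choice of $J$.

\noindent{\bf Step 3.} By diagonalizing the covariance of the entries of $W$, we may assume $N\le d_1d_2\le D$. Let $s=\max(\sigma(W),\Gamma^4\sqrt L\,v(W))$. The array of $W$ is $(s,s\Gamma^{-4})$-admissible, so $\E\norm{W}\le sf(\Gamma^{-4})\le\kappa^2s$. The theorem follows from Step 1.\qed

\section{Conclusion}
We have determined the worst case error of the masked sample covariance of Gaussian data for every mask, and we have given a dimension-free bound that allows dependent observations. Both results come from freezing one copy of the data and applying the exchange inequality twice. Two questions remain. Theorem~\ref{thm:exact} takes a supremum over $\Sigma$, and we do not have a two-sided formula for each pair $(M,\Sigma)$. We also do not know whether the factor $\exp(C\sqrt{\log\log d})$ in Theorem~\ref{thm:general} can be removed. It comes from the constant lost in each use of Lemma~\ref{lemma:rec}.

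\appendix
\section{Proof of Lemma~\ref{lemma:decouple}}\label{app:decouple}
Index the entries of $Z$, $G$ and $G'$ by pairs $s=(a,k)$ and $t=(b,l)$, and put $H_{st}=A_{kl}\,M\circ(c_ac_b^T)$. Then $W_\diamond=\sum_{s,t}G_sG'_tH_{st}$ and
\[
\tr(A)\,M\circ(\hS-\Sigma)=\sum_{s\ne t}Z_sZ_tH_{st}+\sum_s(Z_s^2-1)H_{ss}.
\]
The first sum is four times the average of $\sum_{s\in I,t\notin I}Z_sZ_tH_{st}$ over all index sets $I$. For fixed $I$ the two groups of variables are independent, and $\P(|Z_s|>u)\le2e^{-u^2/K^2}\le C\P(K|G_s|>u)$. Applying (P3) to each group in turn bounds the $L_q$ norm by $CK^2\|\sum_{s\in I,t\notin I}G_sG_t'H_{st}\|_{L_q}$. The last sum is a conditional expectation of $W_\diamond$, so its $L_q$ norm is at most $\norm{W_\diamond}_{L_q}$.

For the second sum, $\P(Z_s^2>u)\le C\P(2K^2|G_sG_s'|>u)$. So (P3) bounds its $L_q$ norm by $CK^2\norm{\sum_sG_sG_s'H_{ss}}_{L_q}$. Finally, $\sum_sG_sG_s'H_{ss}$ is the average of $\sum_{s,t}\epsilon_sG_s\,\epsilon_tG_t'H_{st}$ over all sign vectors $\epsilon$, and each of these matrices has the law of $W_\diamond$.\qed

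\section{Proof of Proposition~\ref{prop:example}}
Let $H$ be an $m\times m$ Hadamard matrix with entries $\pm1$, and let $P=(\mathbf 1\mathbf 1^T+H)/2$. Then $P$ is a 0-1 matrix, $P\circ H=P$ and $\norm{P}\ge(m-\sqrt m)/2\ge m/4$. Put
\[
M_0=\begin{pmatrix}0&P\\P^T&0\end{pmatrix},\qquad S=\frac1{\sqrt m}\begin{pmatrix}0&H\\H^T&0\end{pmatrix},
\]
so that $\norm{S}=1$ and $\norm{M_0\circ S}\ge\sqrt m/4$. Let $M=I_k\otimes M_0$. Draw $\epsilon$ uniformly from $\{\pm1\}^k$, and then draw $x\sim N(0,I_p+\diag(\epsilon)\otimes S)$. The conditional covariance has mean $I_p$ and lies between $0$ and $2I_p$, so $x$ has the stated properties.

Let $\bar\epsilon$ be the average of the sign vectors of the $n$ copies. Given all the signs, $\hS-I_p$ has mean $\diag(\bar\epsilon)\otimes S$. By Jensen's inequality,
\[
\E\|M\circ(\hS-I_p)\|\ge\norm{M_0\circ S}\;\E\max_{j\le k}|\bar\epsilon_j|\ge c\sqrt{m\ell_k/n}.
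\]
The last step is the usual lower bound for the maximum of $k$ independent centered binomial averages, valid for $n\ge\ell_k$.\qed

\end{document}
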